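\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\half}{\tfrac12}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\Lc}{\mathcal L}
\newcommand{\ma}{\mathsf a}
\newcommand{\mn}{\mathsf n}
\newcommand{\one}{\mathbf 1}

\title[The sixth moment from Hecke's integral]{The sixth moment of a modular $L$-function from Hecke's integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that $\int_0^T|L(\half+it,f)|^6\dd t\ll_fT^2(\log T)^6$ for a holomorphic cusp form $f$ of any weight, level and nebentypus. The bound $T^{2+\epsilon}$ is due to Jutila at level one and to Pearce-Crump in general. We thicken the path in Hecke's integral to a tube in $\mathrm{SL}_2(\R)$, apply Cauchy's inequality, and count the integer matrices which make two tubes meet. The proof needs no approximate functional equation, Voronoi formula, exponential sums or spectral theory.
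\end{abstract}

\maketitle

\section{Introduction and main results}

Let $k,N\ge1$ be integers, and let
\[
 f(w)=\sum_{n\ge1}\lambda_f(n)n^{\frac{k-1}2}e^{2\pi inw}
\]
be a holomorphic cusp form of weight $k$ for $\Gamma_1(N)$. This includes every primitive form in $S_k(\Gamma_0(N),\xi)$, for every character $\xi$. The series $L(s,f)=\sum_{n\ge1}\lambda_f(n)n^{-s}$ continues to an entire function, with critical line $\Real s=\half$. Our purpose is to give an elementary proof of the following bound.

\begin{theorem}\label{thm:main}
For every $f\in S_k(\Gamma_1(N))$ and $T\ge2$,
\[
 \int_0^T\bigl|L(\half+it,f)\bigr|^6\dd t\ \ll_f\ T^2(\log T)^6 .
\]
\end{theorem}

This contains the main theorem of Pearce-Crump \cite[Theorem 1.1]{PC}, which is the bound $T^{2+\epsilon}$ for primitive $f$. As in that paper, a fourth moment follows on interpolating with the mean square.

\begin{corollary}\label{cor:fourth}
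For every $f\in S_k(\Gamma_1(N))$ and $T\ge2$,
\[
 \int_0^T\bigl|L(\half+it,f)\bigr|^4\dd t\ \ll_f\ T^{3/2}(\log T)^{7/2}.
\]
\end{corollary}

\subsection{Background}
The model for Theorem \ref{thm:main} is Heath-Brown's bound for the twelfth moment of $\zeta(s)$ \cite{HB}, whose exponent de Faveri and Pandey \cite{dFP} have recently lowered. Jutila \cite[Theorem 4.7]{Jutila} proved the sixth moment bound for cusp forms of level one. Moments over short intervals give another route to such bounds, either through spectral theory, as in Iwaniec \cite{Iwaniec}, or through transformed exponential sums, as in Jutila \cite{Jutila91}.

Pearce-Crump \cite{PC} extended the method of \cite{Jutila} to every level. His proof starts from an approximate functional equation and treats the initial terms by Huxley's large-value theorem. The other terms are divided along Farey arcs and transformed by the Voronoi formula and stationary phase analysis of Booker, Milinovich and Ng \cite{BMN}, in an enlarged range of parameters. A large sieve for the resulting phases at two heights completes the argument.

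None of these tools is used here, and neither is Deligne's bound, the Rankin--Selberg bound or a subconvexity bound. From analysis we take only Stirling's formula, Plancherel's theorem and the second derivative test for an integral. We do not revisit the applications in \cite{PC}.

The ideas behind our proof have several sources. Thickening the cycle of a period in order to compare it with an $L^2$ norm is a device used by Reznikov \cite{Reznikov}. Replacing an automorphic form by an oscillating average of its translates is the method of Venkatesh \cite{Venkatesh}; see also Nelson \cite{Nelson}. The closest precedent is the work of Flaminio, Forni and Tanis \cite{FFT}, who bound a single twisted horocycle integral by rescaling the two transverse directions and counting close returns. Their scaling corresponds to the choice $U=T^{1/3}$ below. A spectral counterpart at one height is Jutila's mean square over Maass forms \cite{Jutila04}. Finally, our use of duality is that of Hal\'asz and Montgomery \cite{Montgomery}. What we add is the observation that the comparison of two heights, which is the difficult part of \cite{Jutila} and \cite{PC}, becomes in this setting a count that needs no cancellation.

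\subsection{Outline of the proof}
Implied constants may depend on $f$, and hence on $k$ and $N$. We take $T$ large and write $\Lc=\log T$. Let $G=\mathrm{SL}_2(\R)$, and let $\Gamma$ be the principal congruence subgroup of level $N$.

For $T\le t\le2T$, Hecke's integral expresses $T^{-1/2}L(\half-it,f)$ as a Fourier integral, along a curve, of a bounded function on $\Gamma\backslash G$. This already gives the mean square (Section \ref{sec:hecke}).

In Section \ref{sec:reduction} we choose a parameter $U\le T^{1/2}$ and replace that function by an average $A$ of its translates. The Fourier integral keeps its size, although $A$ has root mean square $O(U^{-1/2})$. The integral also changes little as the curve moves through a tube $\Omega_t$ of cross-section about $\sigma=T/U^3$.

In Section \ref{sec:two} we cut the tubes into dyadic pieces, each of volume about $\sigma$. A piece of $\Omega_t$ meets the non-trivial $\Gamma$-translates of the corresponding piece of $\Omega_{t'}$ in total volume $O(\sigma^2)$, as random sets would. Near a cusp the overlap is larger, but the tubes then occupy a proportionally smaller part of $\Gamma\backslash G$, so nothing is lost. If $|L(\half-it,f)|\ge V$ on a subset of $[T,2T]$ of measure $R$, Cauchy's inequality now gives
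\[
 RV\ \ll\ U(R\Lc)^{1/2}+R\Lc\,(T/U)^{1/2}.
\]
This has the shape of the final inequality of \cite[Section 1.3]{PC}, with $U^2$ in the role of the dual length $Q$. Taking $U\asymp T\Lc^2V^{-2}$ gives $R\ll T^2\Lc^5V^{-6}$ for $V\gg T^{1/4}\Lc$. The mean square covers smaller $V$.

\section{Hecke's integral and the second moment}\label{sec:hecke}

For $t\ge1$ put $s=\frac k2-it$ and
\[
 Z(t)=t^{\frac{1-k}2}(2\pi)^{-s}e^{\pi is/2}\,\Gamma(s)\,L(\half-it,f).
\]
By Stirling's formula, $|Z(t)|\asymp|L(\half-it,f)|$. Hecke's formula reads
\begin{equation}\label{eq:hecke}
 \int_0^\infty f(xw)\,x^{s}\,\frac{dx}x=w^{-s}\,t^{\frac{k-1}2}Z(t)\qquad(0<\arg w<\pi).
\end{equation}
Indeed, for complex $s$ of large real part, termwise integration shows that the integral is $(-2\pi iw)^{-s}\Gamma(s)L(s-\frac{k-1}2,f)$. The integral is entire in $s$, because $f$ decays exponentially at the cusps $0$ and $\infty$.

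The function $(\Imag w)^{k/2}|f(w)|$ is bounded on the upper half-plane. By the decay at the same two cusps, it is also $O(1/\Imag w)$ and $O(1/\Imag(-1/w))$. Hence, for all $x>0$,
\begin{equation}\label{eq:decay}
 (x/T)^{k/2}|f(xw)|\ll\min(1,\,T/x,\,Tx)\qquad\text{if }|w|\asymp1\text{ and }\Imag w\asymp1/T.
\end{equation}

The next lemma and its proof are classical; compare \cite[Chapter VII]{Titchmarsh}.

\begin{lemma}\label{lem:second}
We have $Z(t)\ll T^{1/2}\Lc$ for $T\le t\le2T$, and $\int_T^{2T}|Z(t)|^2\dd t\ll T\Lc$.
\end{lemma}

\begin{proof}
Take $w=e^{i/T}$, so that $|w^{-s}|=e^{-t/T}\asymp1$, and put $h(x)=(x/T)^{k/2}f(xw)$. By \eqref{eq:hecke},
\[
 |Z(t)|\asymp T^{1/2}\Bigl|\int_0^\infty h(x)x^{-it}\,\frac{dx}x\Bigr|.
\]
By \eqref{eq:decay}, the integrals of $|h|$ and $|h|^2$ against $dx/x$ are both $O(\Lc)$. The triangle inequality gives the first assertion, and Plancherel's theorem gives the second.
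\end{proof}

\section{The reduction}\label{sec:reduction}

Let $0<\eta<1$ be a small constant, depending only on $k$, which is fixed in Lemma \ref{lem:period}. Let
\begin{equation}\label{eq:U}
 \eta^{-1}\le U\le T^{1/2},\qquad\sigma=T/U^3 .
\end{equation}
All estimates below are uniform in $U$.

\subsection{The tubes}
Write
\[
 \mn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
 \ma(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
 \bar\mn(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
\]
In the coordinates $\mn(x)\ma(y)\bar\mn(z)$, Haar measure on $G$ is $dg=y^{-2}\dd x\dd y\dd z$. It is invariant on both sides, and $\Gamma\backslash G$ has finite volume. An element $g=(g_{ij})$ of $G$ whose second column has positive entries is uniquely of the form
\begin{equation}\label{eq:coords}
 g(x,\tau,z)=\mn(x)\ma(x/\tau)\bar\mn(z)
 =\sqrt{\frac\tau x}\begin{pmatrix}x(z+1/\tau)&x\\z&1\end{pmatrix}\qquad(x,\tau>0,\ z\in\R).
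\end{equation}
In these coordinates
\begin{equation}\label{eq:inverse}
 x=\frac{g_{12}}{g_{22}},\qquad\tau=g_{12}g_{22},\qquad z=\frac{g_{21}}{g_{22}},\qquad dg=\frac{dx}x\dd\tau\dd z .
\end{equation}

Let $J$ be the least integer with $2^J\ge T^2$. For $T\le t\le2T$ define
\begin{align*}
 C_t&=\bigl\{(\tau,z):\ T\le\tau\le2T,\ \ |\tau-t|\le T/U,\ \ |z|\le U^{-2},\ \ |z+1/\tau|\le U^{-2}\bigr\},\\
 \Omega_t&=\bigl\{g(x,\tau,z):\ 2^{-J}\le x\le2^J,\ \ (\tau,z)\in C_t\bigr\}.
\end{align*}
Since $1/\tau\le U^{-2}$, the area $|C_t|$ lies between $\sigma$ and $4\sigma$. The last condition in $C_t$ serves only to make the two ends of the tube symmetric.

\subsection{The averaged form}
The function $F(g)=(g_{21}i+g_{22})^{-k}f(gi)$ on $G$ is bounded and left $\Gamma$-invariant. So is
\[
 A(g)=\int_0^1F\bigl(g\,\ma(e^v)\mn(\eta U)\bigr)\exp(-i\eta Ue^v)\dd v .
\]
We show that $A$ still detects $Z(t)$, and that it is small in mean square. With $x$ as in \eqref{eq:inverse}, put
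\[
 \Pi(t)=\int_{\Omega_t}A(g)\,x^{-it}\dd g .
\]

\begin{lemma}\label{lem:period}
If $\eta$ is small enough in terms of $k$, then for $T\le t\le2T$
\[
 Z(t)\ll T^{1/2}\sigma^{-1}|\Pi(t)|+1 .
\]
\end{lemma}

\begin{proof}
Fix $(\tau,z)\in C_t$ and $0\le v\le1$. Put $h=\ma(e^v)\mn(\eta U)$ and $\omega=hi=e^v(\eta U+i)$. By \eqref{eq:coords},
\begin{equation}\label{eq:Fgh}
 F\bigl(g(x,\tau,z)h\bigr)=\Bigl(\frac{e^vx}\tau\Bigr)^{k/2}\frac{f(xw)}{(1+z\omega)^k},
 \qquad w=1+\frac\omega{\tau(1+z\omega)} .
\end{equation}
Here $w$ does not depend on $x$, and $\Imag w=e^v\tau^{-1}|1+z\omega|^{-2}>0$.

By \eqref{eq:U} we have $|\omega|\le4\eta U$, $|z\omega|\le4\eta/U$ and $|t/\tau-1|\le1/U\le\eta$. Hence
\[
 t(w-1)=\omega\bigl(1+O(1/U)\bigr)=\omega+O(\eta),\qquad w-1\ll\eta U/T\le\eta T^{-1/2},
\]
and therefore
\[
 -s\log w=it(w-1)+O\bigl(|w-1|+T|w-1|^2\bigr)=i\omega+O(\eta).
\]
These implied constants depend only on $k$. Applying \eqref{eq:hecke} to \eqref{eq:Fgh}, we obtain
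\[
 \int_0^\infty F\bigl(g(x,\tau,z)h\bigr)x^{-it}\,\frac{dx}x
 =t^{-1/2}Z(t)\,e^{kv/2+i\omega}\bigl(1+O_k(\eta)\bigr).
\]
Since $|w|\asymp1$ and $\Imag w\asymp1/T$, the bound \eqref{eq:decay} shows that the ranges $x<2^{-J}$ and $x>2^J$ contribute $O(1/T)$.

Now multiply by $\exp(-i\eta Ue^v)$, and integrate over $v$ and over $C_t$. As $i\omega=i\eta Ue^v-e^v$, the oscillation cancels, and
\[
 \Pi(t)=|C_t|\,t^{-1/2}Z(t)\Bigl(\int_0^1\exp(kv/2-e^v)\dd v+O_k(\eta)\Bigr)+O(\sigma/T).
\]
The integral is a positive constant. We fix $\eta$ so that the term $O_k(\eta)$ is at most half of it in absolute value, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
Uniformly for $g\in G$,
\[
 \int_0^1\bigl|A\bigl(g\,\ma(e^u)\bigr)\bigr|^2\dd u\ll U^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\psi(v)=F(g\,\ma(e^v)\mn(\eta U))$ for $0\le v\le2$, and $\psi(v)=0$ otherwise. Then $\|\psi\|_2\ll1$, and for $0\le u\le1$
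\[
 A\bigl(g\,\ma(e^u)\bigr)=\int_0^1\psi(u+v)\exp(-i\eta Ue^v)\dd v .
\]
As a function of $u\in\R$, the right side has Fourier transform
\[
 \widehat\psi(\nu)\int_0^1\exp\bigl(i(\nu v-\eta Ue^v)\bigr)\dd v .
\]
The second derivative test \cite[Lemma 4.4]{Titchmarsh} states that $|\int e^{i\Phi(v)}\dd v|\le8r^{-1/2}$ over any interval on which $\Phi$ is real and twice differentiable with $|\Phi''|\ge r>0$. It applies here with $r=\eta U$, for every $\nu$. Plancherel's theorem completes the proof.
\end{proof}

\section{The two-height estimate}\label{sec:two}

\subsection{The overlap of two tubes}
Let $X=2^j$ with $-J\le j<J$, and let $\Omega_t(X)$ be the part of $\Omega_t$ on which $X\le x\le2X$. Let $K(X)$ be the image in $\Gamma\backslash G$ of the union of the sets $\Omega_t(X)$ over $T\le t\le2T$, and put
\[
 D(X)=\bigcup_{0\le u\le1}K(X)\,\ma(e^{-u}),\qquad m(X)=1+\max(X,X^{-1})\,\frac{U^2}T .
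\]

\begin{proposition}\label{prop:overlap}
We have
\begin{equation}\label{eq:volume}
 \vol D(X)\ll m(X)^{-1},
\end{equation}
and for all $t,t'\in[T,2T]$, equal or not,
\begin{equation}\label{eq:overlap}
 \sum_{\gamma\in\Gamma,\ \gamma\ne1}\vol\bigl(\Omega_t(X)\cap\gamma^{-1}\Omega_{t'}(X)\bigr)\ll m(X)\,\sigma^2 .
\end{equation}
\end{proposition}

\begin{proof}
The involution
\[
 g\longmapsto\begin{pmatrix}0&1\\1&0\end{pmatrix}g\begin{pmatrix}-1&0\\0&1\end{pmatrix}
\]
of $G$ preserves Haar measure and commutes with right multiplication by $\ma(y)$, and the matrix on the left normalises $\Gamma$. It sends $g(x,\tau,z)$ to $g(1/x,\tau,-z-1/\tau)$, and so maps $\Omega_t(X)$ onto $\Omega_t(1/(2X))$. Since $m(X)\asymp m(1/(2X))$, we may assume that $X\ge1$.

We have $g(x,\tau,z)\ma(e^{-u})=g(x,e^u\tau,e^{-u}z)$. Each point of $D(X)$ therefore has a representative $\mn(x)\ma(y)\bar\mn(z)$ with $y\ge X/(2eT)$ and $|z|\le U^{-2}$. As $\mn(N)\in\Gamma$, we may take $0\le x\le N$. This gives $\vol D(X)\ll T/(XU^2)$. Also $\vol D(X)\le\vol(\Gamma\backslash G)\ll1$, and \eqref{eq:volume} follows.

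For \eqref{eq:overlap}, let $S_\gamma$ be the set of $x$-coordinates of the points of $\Omega_t(X)\cap\gamma^{-1}\Omega_{t'}(X)$. Since $|C_t|\le4\sigma$ and $m(X)\sigma=\sigma+X/U$, it is enough to prove that
\begin{equation}\label{eq:goal}
 \sum_{\gamma\ne1}\int_{S_\gamma}\frac{dx}x\ \ll\ \sigma+\frac XU .
\end{equation}
From here on we ignore the congruence conditions on $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Suppose that $\gamma$ carries $g(x,\tau,z)\in\Omega_t(X)$ to $g(x',\tau',z')\in\Omega_{t'}(X)$. By \eqref{eq:coords} and \eqref{eq:inverse}, the numbers $ax+b$ and $cx+d$ are positive, and
\begin{equation}\label{eq:action}
 x'=\frac{ax+b}{cx+d},\qquad
 \frac{\tau'}\tau=\phi(x):=\frac{(ax+b)(cx+d)}x,\qquad
 z'-z=\frac{cx}{\tau(cx+d)} .
\end{equation}
Moreover
\[
 \Bigl|\frac{\tau'}\tau-\frac{t'}t\Bigr|\le\frac{|\tau'-t'|}\tau+\frac{t'}t\cdot\frac{|t-\tau|}\tau\le\frac3U .
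\]
So $\phi$ maps $S_\gamma$ into an interval $I\subset[\half,2]$ of length $|I|\le6/U$, which does not depend on $\gamma$.

\smallskip\noindent\emph{1. The terms with $c=0$.} Here $a=d=1$ by positivity, $b\ne0$, and $\phi(x)=1+b/x$. Substituting $r=b/x$ bounds the contribution to \eqref{eq:goal} by
\[
 \int_{1+r\in I}\#\{b\ne0:X\le b/r\le2X\}\,\frac{dr}{|r|}\ \le\ 2X|I|\ \ll\ \frac XU ,
\]
since the integers counted have the sign of $r$ and satisfy $1\le|b|\le2X|r|$.

\smallskip\noindent\emph{2. The number of terms with $c\ne0$.} Suppose that $S_\gamma$ is not empty. By \eqref{eq:action},
\[
 (cx+d)^2=\phi(x)\,x/x'\in[\tfrac14,4],
\]
so $\half\le cx+d\le2$. As $|z'-z|\le2U^{-2}$, the last equation in \eqref{eq:action} gives
\begin{equation}\label{eq:c}
 |c|\le\frac{8T}{XU^2}.
\end{equation}
The identities $d=(cx+d)-cx$ and $a=cx'+(cx+d)^{-1}$ give $|a|,|d|\le4|c|X$. For a given $c$ there are thus $O(|c|X)$ choices of $d$. The congruence $ad\equiv1\pmod{|c|}$ then leaves $O(X)$ choices of $a$, and $b$ is determined. So each $c$ accounts for $O(|c|X^2)$ matrices.

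\smallskip\noindent\emph{3. The size of a term with $c\ne0$.} Since $ad-bc=1$,
\[
 x\phi'(x)=acx-\frac{bd}x=2c(ax+b)+1-\phi(x).
\]
On $S_\gamma$ we have $(ax+b)^2=\phi(x)xx'\ge X^2/2$ and $|1-\phi(x)|\le1$. As $|c|X\ge1$, it follows that
\[
 |x\phi'(x)|\ge\sqrt2\,|c|X-1\ge|c|X/3 .
\]
In particular $\phi$ is not constant if $S_\gamma$ is not empty. It then takes each value at most twice, because $x\phi(x)$ is a polynomial of degree at most two. Therefore
\[
 \int_{S_\gamma}\frac{dx}x\ \le\ \frac3{|c|X}\int_{S_\gamma}|\phi'(x)|\dd x\ \le\ \frac{6|I|}{|c|X}\ \ll\ \frac1{|c|XU}.
\]

By steps 2 and 3, each $c\ne0$ contributes $O(X/U)$ to \eqref{eq:goal}. By \eqref{eq:c} these contributions total $O(T/U^3)=O(\sigma)$. With step 1, this proves \eqref{eq:goal}.
\end{proof}

\subsection{The large-value bound}

\begin{proposition}\label{prop:large}
Let $E\subset[T,2T]$ be a set of Lebesgue measure $R$, and let $U$ satisfy \eqref{eq:U}. Then
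\[
 \int_E|Z(t)|\dd t\ \ll\ U(R\Lc)^{1/2}+R\Lc\,(T/U)^{1/2}.
\]
\end{proposition}

\begin{proof}
Choose a measurable function $\theta(t)$ of modulus $1$ with $\theta(t)\Pi(t)=|\Pi(t)|$. Then
\[
 \int_E|\Pi(t)|\dd t=\int_GA(g)p(g)\dd g,\qquad\text{where}\quad
 p(g)=\int_E\theta(t)\,x^{-it}\,\one_{\Omega_t}(g)\dd t .
\]
For fixed $(\tau,z)$, the function $p$ is a Fourier integral in the variable $\log x$, cut off to $2^{-J}\le x\le2^J$. Applying Plancherel's theorem and then integrating over $(\tau,z)$ gives
\begin{equation}\label{eq:diagonal}
 \|p\|_2^2=\int_G|p(g)|^2\dd g\le2\pi\int_E|C_t|\dd t\ll R\sigma .
\end{equation}

Let $p_X$ be the part of $p$ with $X\le x\le2X$, and put $P_X(g)=\sum_{\gamma\in\Gamma}|p_X(\gamma g)|$. This is a function on $\Gamma\backslash G$ supported in $K(X)$. By unfolding,
\[
 \int_{\Gamma\backslash G}P_X(g)^2\dd g=\sum_{\gamma\in\Gamma}\int_G|p_X(g)|\,|p_X(\gamma g)|\dd g
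 \ \ll\ \|p_X\|_2^2+R^2m(X)\sigma^2 .
\]
For the terms $\gamma\ne1$ we have used the trivial bound $|p_X(g)|\le\int_E\one_{\Omega_t(X)}(g)\dd t$ and then \eqref{eq:overlap}.

By right invariance of the measure, Lemma \ref{lem:small} and \eqref{eq:volume},
\[
 \int_{K(X)}|A(g)|^2\dd g\ \le\ \int_0^1\int_{D(X)}\bigl|A\bigl(g\,\ma(e^u)\bigr)\bigr|^2\dd g\dd u\ \ll\ \frac1{Um(X)} .
\]
Since $m(X)\ge1$, Cauchy's inequality now gives
\[
 \int_G|A(g)p_X(g)|\dd g=\int_{K(X)}|A(g)|P_X(g)\dd g\ \ll\ U^{-1/2}\bigl(\|p_X\|_2+R\sigma\bigr).
\]
There are $2J\ll\Lc$ values of $X$, and $\sum_X\|p_X\|_2\le(2J)^{1/2}\|p\|_2$. Hence, by \eqref{eq:diagonal},
\[
 \int_E|\Pi(t)|\dd t\ \ll\ U^{-1/2}\bigl((R\Lc\sigma)^{1/2}+R\Lc\sigma\bigr).
\]
Lemma \ref{lem:period} and $\sigma=T/U^3$ give the proposition. The term $1$ in that lemma contributes $R$, which is absorbed by $R\Lc(T/U)^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
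Let $R=R(V)$ be the measure of the set $E$ of $t\in[T,2T]$ with $|Z(t)|\ge V$. Let $B$ be a large constant depending on $f$, and put $V_0=BT^{1/4}\Lc$. Suppose that $V\ge V_0$ and $R>0$, and take
\[
 U=B^2T\Lc^2V^{-2}.
\]
Then $U\le T^{1/2}$. Lemma \ref{lem:second} gives $V\ll T^{1/2}\Lc$, so $U\ge\eta^{-1}$ if $B$ is large. By Proposition \ref{prop:large},
\[
 RV\ll U(R\Lc)^{1/2}+RV/B ,
\]
with an implied constant independent of $B$. We fix $B$ so large that the last term can be absorbed on the left. Then
\[
 R(V)\ll U^2\Lc V^{-2}\ll T^2\Lc^5V^{-6}\qquad(V\ge V_0).
\]

By Lemma \ref{lem:second}, $R(2^jV_0)$ vanishes for all but $O(\Lc)$ integers $j\ge0$. The mean square in the same lemma then gives
\[
 \int_T^{2T}|Z(t)|^6\dd t\ \le\ V_0^4\int_T^{2T}|Z(t)|^2\dd t+\sum_{j\ge0}(2^{j+1}V_0)^6R(2^jV_0)\ \ll\ T^2\Lc^6 .
\]
Recall that $|Z(t)|\asymp|L(\half-it,f)|$. Summing over dyadic ranges, with bounded $t$ contributing $O(1)$, we obtain
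\[
 \int_0^T\bigl|L(\half-it,f)\bigr|^6\dd t\ll T^2\Lc^6 .
\]
Finally we apply this to $\bar f(w)=\overline{f(-\bar w)}$, which also lies in $S_k(\Gamma_1(N))$ and satisfies $|L(\half-it,\bar f)|=|L(\half+it,f)|$. This proves Theorem \ref{thm:main}.

In the same way Lemma \ref{lem:second} gives $\int_0^T|L(\half+it,f)|^2\dd t\ll T\Lc$. The fourth moment is at most the geometric mean of the second and the sixth, and this proves Corollary \ref{cor:fourth}. \qed

\section*{Use of artificial intelligence}

The proof was found, and this paper written, by an AI system.

\end{document}
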